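\documentclass[11pt]{amsart}
\usepackage{amssymb,url}
\usepackage[margin=1in]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}{Proposition}
\renewcommand{\theproposition}{\Alph{proposition}}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}

\newcommand{\bz}{\mathbb Z}
\newcommand{\bff}{\mathbb F}
\newcommand{\cs}{\,\#\,}
\newcommand{\sss}{S^2\!\times\!S^2}
\newcommand{\sts}{S^2\widetilde\times S^2}
\newcommand{\cpone}{\mathbb CP^1}
\newcommand{\cptwo}{\mathbb CP^2}
\newcommand{\cptwobar}{\smash{\overline{\mathbb CP}^2}}
\newcommand{\del}{\partial}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Pin}{\operatorname{Pin}}
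\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spinc}{spin$^c$}

\begin{document}

\title{An exotic Gluck twist \\ in a simply-connected $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gluck twist on a null-homotopic $2$-sphere is shown to change the smooth structure of a compact simply-connected $4$-manifold with boundary. It follows that the $4$-dimensional light bulb theorem is false for dual spheres of square one.
\end{abstract}

\maketitle
\parskip 3pt

\section{Introduction}

Gabai's light bulb theorem \cite{gabai} provides an isotopy between two homologous $2$-spheres in a simply-connected $4$-manifold as soon as they have a common \emph{dual} of square zero; a dual is an embedded sphere meeting each of them transversely in one point. Auckly, Kim, Melvin, Ruberman and Schwartz \cite{akmrs} turned this into a stabilization theorem. Given homologous surfaces of equal genus with simply-connected complements, they build such a dual after summing once with $\sss$, or with the twisted bundle $\sts$ if the surfaces are \emph{characteristic} (dual to $w_2$). The two cases arise because every dual of a characteristic surface has odd square. Hayden, Kang and Mukherjee \cite{hkm}, building on \cite{kang}, showed that in a manifold with boundary the twisted summand cannot always be traded for the untwisted one.

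This leaves open the question behind the dichotomy: \emph{is an odd dual enough}? That is, must two homologous spheres be isotopic if they already share a dual of square $\pm1$? The question contains an old one. The \emph{Gluck twist} $V_S$ of a $4$-manifold $V$ along a $2$-sphere $S$ of square zero is formed by cutting out a neighborhood $S^2\times D^2$ and regluing it by the nontrivial loop of rotations of $S^2$ \cite{gluck}. The spheres $\cpone$ and $S\cs\cpone$ in $V\cs\cptwo$ share a dual of square one, and blowing them down gives $V$ and $V_S$ respectively (Melvin \cite{melvin}). So a light bulb theorem for odd duals would show that twisting a null-homotopic sphere never changes a simply-connected $4$-manifold, Gluck's case $V=S^4$ included.

Exotic Gluck twists in nonorientable manifolds were found by Akbulut \cite{akbulut}, and further ones by Kasprowski, Powell and Ray \cite{kpr}, who ask for orientable examples \cite[Question 1.7]{kpr}. In the other direction, Akbulut and Yasui \cite{ay} showed that a twist has no effect if surgery on the sphere leaves an odd spherical class. The difficulty is that $V$ and $V_S$ become diffeomorphic after one blow-up, with either orientation. When $V$ is simply-connected and $S$ is null-homotopic, invariants that can be recovered from a blow-up are therefore of no use.

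In this note it is shown that such a twist can nevertheless be exotic, and so an odd dual is not enough. The examples have nonempty boundary, and the proof says nothing about $S^4$ or other closed manifolds. The twist is detected by the central element $-1\in\Pin(2)$, acting on Manolescu's Seiberg--Witten Floer homotopy type. The idea that a rotation of the framing shows up as this sign comes from work of Kronheimer and Mrowka \cite{km} and Lin \cite{lin} on Dehn twists, and Hendricks, Hom, Stoffregen and Zemke \cite{hhsz} have a mod $2$ formula for the same rotation in involutive Heegaard Floer homology. What is added here is that a suitably placed $\bz/2$ in \emph{integral} Floer homology forces $-1$ to act nontrivially, together with a construction of $3$-manifolds having such a class. The $2$ comes from a binomial coefficient in a computation of contact invariants by Ghiggini and Van Horn-Morris \cite{gvhm}.

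\section{The twist is exotic}

\begin{theorem*}
There is a compact simply-connected smooth $4$-manifold $V$, and a null-homotopic $2$-sphere $S$ smoothly embedded in its interior, such that $V_S$ is homeomorphic to $V$ relative to the boundary but is not diffeomorphic to $V$. One can take $V$ to be spin and negative definite, with $b_2=3$ and with boundary a rational homology sphere.
\end{theorem*}

The strategy is to start with a simply-connected spin cobordism $Z$ between two $3$-manifolds, and to let $S$ be the meridian of an arc joining its two ends. If the twist on $S$ were trivial, then $Z$ would have a diffeomorphism that rotates the framing of this arc. Floer theory rules that out when the ends of $Z$ have the following property.

Write $\Lambda=\bz_{(2)}$ and $\bff=\bz/2$, and let $\HF$ denote Heegaard Floer homology $\HF^+$ with coefficients in $\Lambda$. Call a spin rational homology sphere $(Y,\fs)$ \emph{special of height $d$} if for all integers $k\ge-3$
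\[
\HF_{d+k}(Y,\fs)\cong
\begin{cases}
\bz/2 & \text{if } k=1,\\
\Lambda^2 & \text{if } k=2,\\
\Lambda & \text{if } k=4,6,8,\dots,\\
0 & \text{otherwise,}
\end{cases}
\]
and $U\colon \HF_{d+k+2}\to\HF_{d+k}$ is split injective for all even $k\ge2$. Nothing is required in lower degrees.

Now let $Z$ be a simply-connected spin cobordism from $Y$ to $Y'$. A diffeomorphism of $Z$ that is the identity near $\del Z$ has a unique lift to the spin bundle that is the identity over $Y$. Call the diffeomorphism \emph{twisted} if this lift is $-1$ over $Y'$.

\begin{proposition}\label{A}
Let $Z$ be a simply-connected, negative definite, spin cobordism from a special manifold of height $d$ to a special manifold of height $d+b_2(Z)/4$. Then $Z$ has no twisted diffeomorphism.
\end{proposition}

\begin{proposition}\label{B}
There is such a cobordism with $b_2(Z)=3$.
\end{proposition}

These are proved in the next two sections. Here is how they give the theorem.

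\begin{proof}[Proof of the theorem]
Take $Z$ from Proposition~\ref{B}, with ends $Y$ and $Y'$, and remove a neighborhood $I\times B^3$ of an arc joining the ends. The result $X$ is simply-connected and has the same intersection form as $Z$. Its boundary is $-Y\cs Y'$, with neck $I\times S^2$. Let $\rho_t$ be a loop generating $\pi_1(SO(3))$, constant near its endpoints, and let $T$ be the diffeomorphism of $\del X$ given by $(t,x)\mapsto(t,\rho_tx)$ on the neck and by the identity elsewhere.

The map $T$ does not extend to a diffeomorphism of $X$. If it did, one could extend further over $I\times B^3$ by the same formula, obtaining a diffeomorphism of $Z$ that is the identity on $\del Z$, and after an isotopy near $\del Z$. Its derivative along the arc is the nontrivial loop in $SO(4)$. So it would be twisted, contrary to Proposition~\ref{A}. On the other hand, $\del X$ is a rational homology sphere and $T$ acts trivially on its homology. By Boyer's classification \cite[Theorem 0.7 and Proposition 0.8]{boyer}, $T$ extends to a homeomorphism of $X$ that acts trivially on $H_2(X)$.

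Akbulut and Ruberman \cite[Theorem A and its proof]{ar} show that for any boundary diffeomorphism $T$ that extends topologically but not smoothly, there is a homology cobordism $C$ starting at $\del X$ with two properties: the inclusion $X\subset X\cup C$ is a homotopy equivalence, and $X\cup C$ is not diffeomorphic to $X\cup_TC$. These two manifolds are homeomorphic by a map that is the identity on $C$.

Set $V=X\cup C$, and let $S$ be the sphere $\{1/2\}\times S^2$ of the neck, pushed into the interior of $X$. It bounds a punctured copy of $Y$, so it is null-homologous, and hence null-homotopic. In a collar of the neck, $S$ has a neighborhood $D^2\times S^2$, where $D^2$ is a disk in a square. Join $\del D^2$ to the side of the square lying in $\del X$ by a strip, and rotate $S^2$ by $\rho_t$ as the width of the strip is crossed. This is a diffeomorphism of the exterior of $S$ in $X$ that restricts to the Gluck map on one boundary component and to $T$ on the other. Thus $V_S\cong X\cup_TC$.
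\end{proof}

\section{The obstruction}

Let $G=\Pin(2)=S^1\cup jS^1$, with central element $c=-1$. Recall that $H^*(BG;\bff)=\bff[q,v]/(q^3)$ with $\deg q=1$ and $\deg v=4$. The class $v$ is pulled back from $BSU(2)$, so $\Sq^1v=0$, and it restricts to $U^2\in H^4(BS^1;\bff)$. All homology groups in this section are reduced. Two facts from Seiberg--Witten theory will be used.

\noindent{\bf (a)} To a spin rational homology sphere $(Y,\fs)$ with a metric, Manolescu \cite{man1,man2} associates a finite based $G$-complex $A$, defined up to suspension, with a rational normalization of its gradings. The $S^1$-fixed set of $A$ is a sphere, and $G$ acts freely away from it. The Borel homology $H_*^{S^1}(A;\bz)$ is isomorphic to $\HF^+(Y,\fs;\bz)$ as a graded $\bz[U]$-module, by Lidman--Manolescu \cite{lm} and Kutluhan--Lee--Taubes \cite{klt}. (The absolute gradings can be compared with $\bff$ coefficients, where they agree by \cite{cg,hr,ramos}.)

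\noindent{\bf (b)} A negative definite spin cobordism $Z$ with $b_1=0$ between two such manifolds induces, after suitable suspensions, a $G$-map $f\colon A\to A'$. This is the relative Bauer--Furuta invariant \cite{man1,man2,khan}. It raises the normalized grading by $b_2(Z)/4$, and it is a homotopy equivalence on $S^1$-fixed sets. With the metric and spin bundle fixed near $\del Z$, its stable $G$-homotopy class does not depend on the metric in the interior.

\begin{proof}[Proof of Proposition~\ref{A}]
Shift the gradings so that $A$ and $A'$ both have height $0$. By the hypothesis on heights, $f$ then preserves degree. Suppose that $\psi$ is a twisted diffeomorphism of $Z$.

The lift of $\psi$ to the spin bundle identifies the Seiberg--Witten equations for a metric $g$ on $Z$ with those for $\psi^*g$. It acts as the identity on configurations over $Y$. Over $Y'$ it fixes forms and negates spinors, which is the action of $c$. So the maps in (b) defined by $g$ and by $\psi^*g$ differ by $c$, and after suspending there is a $G$-homotopy $H$ from $f$ to $cf$. (It does not matter whether $c$ is also made to act on the suspension coordinates. It acts trivially on the real ones, and $-1$ can be joined to $1$ through quaternionic linear maps on the others.)

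This homotopy has a consequence in ordinary homology. Any loop of maps $A\to A'$ induces a homomorphism $H_k(A;\Lambda)\to H_{k+1}(A';\Lambda)$, and this is additive under concatenation of loops. Let $h$ be induced by the loop that runs from $f$ to $cf$ along $e^{i\pi t}f$ and returns along $H$. Conjugation by $j$ preserves $H$ and replaces $e^{i\pi t}$ by $e^{-i\pi t}$. The difference between the loop and its conjugate is therefore the full circle $e^{i\theta}f$. Writing $\Phi\colon H_k(A';\Lambda)\to H_{k+1}(A';\Lambda)$ for the action of the fundamental class of $S^1$, one obtains
\begin{equation}\label{transfer}
\Phi f_*=h-j_*hj_*^{-1}.
\end{equation}
It will be shown that on $H_1(A;\Lambda)$ the right side vanishes and the left side does not.

Consider the Gysin sequence, with $\Lambda$ coefficients, for $A$ or $A'$:
\[
\cdots\to H^{S^1}_{k+1}\xrightarrow{\ U\ }H^{S^1}_{k-1}\xrightarrow{\ \delta\ }H_k\xrightarrow{\ \pi\ }H^{S^1}_k\xrightarrow{\ U\ }H^{S^1}_{k-2}\to\cdots .
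\]
Here $\Phi=\delta\pi$. Since the Borel groups vanish in degrees $-1$ and $0$, the map $\pi\colon H_1\to H_1^{S^1}=\bz/2$ is an isomorphism. Since $H_3^{S^1}=0$ and $H_2^{S^1}$ is free, $\delta$ maps $H_1^{S^1}$ isomorphically onto the torsion subgroup of $H_2$. So $h$ sends $H_1(A)=\bz/2$ into the torsion subgroup $\bz/2$ of $H_2(A')$. As $j$ acts trivially on any group of order two, the right side of \eqref{transfer} vanishes on $H_1(A)$. Also $\Phi$ is injective on $H_1(A')$. It remains to see that $f_*$ is nonzero on $H_1^{S^1}$.

For this, switch to cohomology with $\bff$ coefficients, and use the Gysin sequence of the double cover $BS^1\to BG$:
\[
\cdots\to H_G^{k-1}\xrightarrow{\ q\ }H_G^k\xrightarrow{\ \res\ }H_{S^1}^k\xrightarrow{\ \tr\ }H_G^k\xrightarrow{\ q\ }H_G^{k+1}\to\cdots .
\]
As a graded $\bff[q]$-module, $H_G^*(A)$ is a sum of cyclic modules, or \emph{strings}, each occupying at most three consecutive degrees. By exactness, $\dim H^k_{S^1}$ is the number of strings beginning in degree $k$ plus the number ending there. By the universal coefficient theorem these dimensions are
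\[
\begin{array}{c|ccccccccccc}
k&-2&-1&0&1&2&3&4&5&6&7&\cdots\\ \hline
\dim H^k_{S^1}&0&0&0&1&3&0&1&0&1&0&\cdots
\end{array}
\]
So no string meets the degrees $-2,-1,0$. Exactly one string begins in degree $1$, say with generator $a$. It cannot end in degree $1$ or $3$, so it is $\{a,qa\}$. The other two endpoints in degree $2$ belong to a single string of length one, since two longer strings would both have to end in degree $4$. The higher strings then occupy the degrees $\{4k,4k+1,4k+2\}$ for $k\ge1$.

In particular $H^1_G$ is spanned by $a$, and $H^2_G$ has dimension two. Because $H_1^{S^1}(A;\Lambda)$ has order exactly two, $\res\Sq^1a=\Sq^1\res a$ is nonzero, while $\res(qa)=0$. Thus $qa$ and $\Sq^1a$ form a basis for $H_G^2$.

By the condition on $U$, there is a class $x\in H^2_{S^1}$ with $U^kx\ne0$ for all $k$. No string begins in degree $4k+2$ when $k\geq1$, so $\tr$ is injective in those degrees, and
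\[
v^k\tr x=\tr(U^{2k}x)\ne0 .
\]
But $\tr x$ is a combination of $qa$ and $\Sq^1a$, and multiplication by $v$ commutes with both $q$ and $\Sq^1$. Hence $v^ka\neq0$ for all $k$.

The same holds for the generator $a'$ of $H^1_G(A')$. In high degrees the $G$-Borel cohomology of $A$ and $A'$ restricts isomorphically to that of their $S^1$-fixed sets, so $f^*$ is an isomorphism there by (b). Therefore $v^kf^*a'\neq0$ for large $k$, and $f^*a'=a$. Restricting to $S^1$ shows that $f^*$ is nonzero on $H^1_{S^1}$, and so $f_*$ is nonzero on $H_1^{S^1}$. This contradicts \eqref{transfer}.
\end{proof}

\section{Building the cobordism}

The plan is to kill contact invariants by surgery, in two stages, leaving a group of order two. The fundamental group is then killed by handles that do not change the Floer homology. Three lemmas carry this out. Integral cobordism maps and contact invariants are defined up to sign \cite{os:four,os:contact,gartner}, which is all that is needed.

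Let $K$ be an oriented knot in a rational homology sphere $Y$, with a given Seifert surface of genus $g$. Write $P(Y,K,\fs)=\HFK(Y,K,\fs,-g)$. This is the homology of the lowest level of the knot filtration, so it has a natural degree preserving map
\[
i\colon P(Y,K,\fs)\to\HF(Y,\fs).
\]
If $K$ is the binding of an open book for a contact structure $\xi$ on $-Y$, and $Y$ is an integral homology sphere, then $P\cong\Lambda$ and $i$ sends a generator to the contact invariant $c(\xi)$ \cite{os:contact}.

\begin{lemma}\label{kill}
Suppose that $g\ge2$ and $\fs$ is a spin structure. Let $W\colon Y\to Y^*$ be the trace of surgery on $K$ with framing $2-2g$. Let $\ft$ be the spin structure on $W$ extending $\fs$, and $\fs^*$ its restriction to $Y^*$. Then there is an exact sequence
\[
\cdots\to P_k\oplus P'_k\xrightarrow{\ i+i'\ }\HF_k(Y,\fs)\xrightarrow{\ F_{W,\ft}\ }\HF_{k+1/4}(Y^*,\fs^*)\to P_{k-1}\oplus P'_{k-1}\to\cdots,
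\]
where $P=P(Y,K,\fs)$, and $i'\colon P'\to\HF(Y,\fs)$ differs from $i$ by graded isomorphisms of its source and target.
\end{lemma}

\begin{proof}
Put $p=2g-2$ and $C=\mathit{CFK}^\infty(Y,K,\fs)$, with filtrations $(i,j)$. Since $\HFK$ vanishes outside Alexander gradings $[-g,g]$, one may assume that $|j-i|\le g$ on all generators. The surgery formula of Ozsv\'ath and Szab\'o (\cite[Theorem 1.1]{os:integer}, and \cite[Theorem 6.1]{os:rational} for rational homology spheres) identifies $\HF(Y^*,\fs^*)$ with the homology of the cone of
\[
\bigoplus_s A_s\longrightarrow\bigoplus_s B_s,\qquad s\equiv g-1\pmod p,
\]
where $A_s=C\{\max(i,j-s)\ge0\}$ and $B_s=C\{i\ge0\}$. The map is the sum of the projections $v_s\colon A_s\to B_s$ and the maps $h_s\colon A_s\to B_{s-p}$, each of which is the projection to $C\{j\ge s\}$ followed by a homotopy equivalence. The inclusion of $B_{1-g}$ induces $F_{W,\ft}$.

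The map $v_s$ is an isomorphism for $s\ge g$, and $h_s$ is a homotopy equivalence for $s\le-g$, so these terms cancel with their targets. Only $A_{\pm(g-1)}$ and three copies of $B$ remain, with $B_{1-g}$ in the middle. The projection in $h_{1-g}$ is onto with kernel $C\{i=0,\,j=-g\}$, and $v_{g-1}$ is onto with kernel $C\{i=-1,\,j=g-1\}$. Cancelling the two outer copies of $B$ leaves the cone of a map from the sum of these kernels to $B_{1-g}$. On the first kernel this map is the inclusion, which induces $i$. On the second it is the corresponding inclusion with the two filtrations exchanged, followed by an equivalence. Since $\fs$ is self-conjugate, exchanging the filtrations does not change the filtered homotopy type of $C$ \cite[\S3.5]{os:knots}.
\end{proof}

A $2$-handle attached away from the Seifert surface induces, in each \spinc\ structure, a filtered map of knot complexes \cite[\S8]{os:knots}. It thus gives a map on $P$ which commutes with $i$ and the usual cobordism map, and has the same degree. The next lemma concerns these maps with $\bff$ coefficients, where they satisfy the composition law \cite{zemke}. They also satisfy the blow-up formula, by the local computation of \cite[Theorem 3.7]{os:four}: summing with $\cptwobar$ leaves the map unchanged if $c_1$ is $\pm1$ on the exceptional sphere, and makes it zero otherwise. Related naturality results for contact invariants were proved by Mark and Tosun \cite{mt}.

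\begin{lemma}\label{page}
Let $K$ be a fibered knot in an integral homology sphere $Y$, and let $J$ be a nonseparating curve on a page, with page framing $\tau\ge2$. Give $K$ a Seifert surface $\Sigma$ by choosing a different page. For $p>0$ let $W$ be the trace of $(-p)$-surgery on $J$, and let $\ft_m$ be the \spinc\ structure whose Chern class takes the value $m$ on a fixed generator $\alpha$ of $H_2(W)$. Let $x_m$ be the image of the generator $x$ of $P(Y,K;\bff)$ under the map induced by $(W,\ft_m)$. Then some set of the $x_m$ is a basis for
$\bigoplus_\fs P(Y_{-p}(J),K,\fs;\bff)$.
\end{lemma}

\begin{proof}
For $n\neq0$ write $Q_n=\bigoplus_\fs P(Y_n(J),K,\fs;\bff)$. By Juh\'asz \cite[Theorem 1.5]{juh2}, this is the sutured Floer homology of $Y_n(J)$ cut along $\Sigma$, which is $\Sigma\times I$ surgered along $J$. Decomposing along product disks does not change this homology \cite[Lemma 9.13]{juh1}, and reduces the manifold to a solid torus with two sutures, each meeting a meridian $|n-\tau|$ times. So $\dim Q_n=|n-\tau|$ \cite[\S9]{juh3}. In particular $\dim Q_{-p}=k$, where $k=p+\tau$, and it suffices to find $k$ independent elements $x_m$.

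Since $Q_\tau=0$, the surgery triangle \cite[Theorem 8.2]{os:knots} shows that the trace $W_0$ of $(\tau-1)$-surgery on $J$ induces an isomorphism onto $Q_{\tau-1}$. So some \spinc\ structure on $W_0$ sends $x$ to a nonzero element. Let $m_0$ be the value of its Chern class on a generator of $H_2(W_0)$.

Attach $2$-handles to $Y_{-p}(J)$ along $k-1$ meridians of $J$, each with framing $-1$, to form a cobordism $W'$ to $Y_{\tau-1}(J)$. Then
\[
W\cup W'\cong W_0\cs(k-1)\cptwobar .
\]
Orient the exceptional spheres $E_l$ so that $\alpha\cdot E_l=1$. The generator of $H_2(W_0)$ can then be taken to be $\alpha+\sum E_l$. A \spinc\ structure on $W\cup W'$ is determined by the values $m$ and $e_l$ of its Chern class on $\alpha$ and the $E_l$.

Let $m$ range over the $k$ numbers $m_0-(k-1),\,m_0-(k-3),\,\dots,\,m_0+(k-1)$. For each one choose $e_l=\pm1$ with $m+\sum e_l=m_0$, and let $\varphi_m\colon Q_{-p}\to Q_{\tau-1}$ be induced by the restriction $\fu_m$ of this \spinc\ structure to $W'$. By the blow-up formula, $\varphi_m(x_m)\neq0$.

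Suppose that $\varphi_m(x_{m'})\ne0$ for another $m'$ in the range. Then $\ft_{m'}$ and $\fu_m$ glue together, and the result differs from the original structure by a nonzero multiple $r$ of the Poincar\'e dual of $\alpha$. Its Chern class takes the values $m'=m-2rp$ and $e_l+2r$. The blow-up formula forces $r=\pm1$ and $e_l=-r$ for all $l$. Thus $m$ is an endpoint of the range, and since $p<k-1$, the number $m'$ is not. Given a linear relation among the $x_m$, one can therefore apply the $\varphi_m$ to remove first the interior terms and then the two end terms.
\end{proof}

\begin{lemma}\label{negative}
Let $\gamma$ be any knot in a spin rational homology sphere $(Y,\fs)$. Attach a $2$-handle along $\gamma$ with a sufficiently negative framing for which $\fs$ extends to a spin structure $\ft$ on the trace $W\colon Y\to Y'$. Then $W$ is negative definite, and $F_{W,\ft}\colon\HF(Y,\fs)\to\HF(Y',\ft|_{Y'})$ is an isomorphism, of degree $1/4$.
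\end{lemma}

\begin{proof}
A cobordism map is an isomorphism on $\HF$ exactly when it is one on $\widehat{\HF}$. By duality \cite[Theorem 3.5]{os:four}, it is therefore enough to treat $W$ as a cobordism from $-Y'$ to $-Y$. Here $-Y'$ is a large positive surgery on $\gamma\subset-Y$.

Put $\fs'=\ft|_{Y'}$. The \spinc\ structures on $W$ extending $\fs'$ are $\ft+r\beta$ for $r\in\bz$, where $\beta$ is dual to the core of the handle. The rational number $\beta^2$ tends to $-\infty$ with the framing, so $W$ is negative definite. The map induced by $\ft+r\beta$ has degree $r^2\beta^2+1/4$.

The large surgery theorem \cite[Theorem 4.1]{os:rational} identifies $\CF^+(-Y',\fs')$ with one of the complexes $A_\zeta$ associated to the knot, where $\zeta$ is a relative \spinc\ structure. It also identifies the two maps $v_\zeta$ and $h_\zeta$ from $A_\zeta$ to $\CF^+(-Y)$ with those induced by two consecutive extensions of $\fs'$. The complexes $A_\zeta$ and these maps do not depend on the framing, and for all but finitely many $\zeta$ one of the two maps is an equivalence.

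The degrees of consecutive extensions differ by at least $|\beta^2|$. So once the framing is negative enough, $\zeta$ is not one of the finitely many exceptions, and some $\ft+r\beta$ induces an isomorphism. Comparing this with the inequality of correction terms given by $\ft$ \cite[\S9]{os:graded} yields
\[
d\big(-Y,(\ft+r\beta)|_Y\big)=d(-Y',\fs')+r^2\beta^2+\tfrac14\ \le\ d(-Y,\fs)+r^2\beta^2 .
\]
Since $Y$ has only finitely many correction terms, $r=0$ when $|\beta^2|$ is large.
\end{proof}

The construction starts from the Brieskorn sphere $Y_0=\Sigma(2,3,23)$, for which
\[
\HF^+(Y_0;\bz)\cong\mathcal T_{(2)}\oplus\bz^3_{(1)},\qquad \mathcal T=\bz[U,U^{-1}]/U\bz[U].
\]
The subscripts give the lowest degrees. Ghiggini and Van Horn-Morris \cite{gvhm} (the case $n=4$ of their work) describe contact structures $\eta_{-2},\eta_0,\eta_2$ and $\xi$ on $-Y_0$, called $\eta^4_{0,j}$ and $\eta^4_{2,0}$ there, with the following properties over $\bz$. The invariants $c_j=c(\eta_j)$ form a basis for $\HF^+_1(Y_0;\bz)$. The structure $\eta_{-2}$ is conjugate to $\eta_2$, meaning that the coorientation is reversed. And for suitable choices of sign,
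\begin{equation}\label{binomial}
c(\xi)=c_{-2}-2c_0+c_2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{B}]
First kill $c_2$ and $c_{-2}$. Let $J$ be the connected binding of an open book for $\eta_2$ of genus $g_1\ge4$, and put $p=2g_1-2\ge6$. Let $(Y_1,\fs_1)$ be the result of $(-p)$-surgery on $J\subset Y_0$, and let $F\colon\HF(Y_0)\to\HF(Y_1,\fs_1)$ be the spin cobordism map.

In Lemma~\ref{kill}, the groups $P$ and $P'$ are copies of $\Lambda$ in degree $1$. So $\ker F$ is generated by two elements, one of which is $c_2$. Reversing the orientations of the binding and the pages gives an open book for the conjugate contact structure, and does not change the surgery. Hence $\ker F$ contains $c_{-2}$ as well. As $c_2$ and $c_{-2}$ span a direct summand of rank two, they span $\ker F$, the map $i+i'$ is injective, and $F$ is onto. Subtract $1/4$ from all gradings on $Y_1$. Then, by \eqref{binomial},
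\[
\HF(Y_1,\fs_1)=(\mathcal T_{(2)}\otimes\Lambda)\oplus\Lambda y,\qquad y=F(c_0),\qquad \deg y=1,\qquad F(c(\xi))=-2y .
\]

Next kill $2y$. Make $J$ Legendrian with respect to the other contact structure $\xi$, with Thurston--Bennequin number at most $-2$. There is an open book for $\xi$, with connected binding $K$ and genus $g\ge2$, having $J$ as a nonseparating curve on a page, with page framing equal to the contact framing \cite[\S4]{etnyre}. In the oppositely oriented manifold $Y_0$ this framing is some $\tau\ge2$. A different page survives the surgery on $J$, and serves as a Seifert surface for $K$ in $Y_1$.

By Lemma~\ref{page}, the space $P(Y_1,K,\fs_1;\bff)$ has a basis consisting of elements $x_m$ for which $\ft_m$ restricts to $\fs_1$, that is, with $m=2pr$. The generator $x$ has degree $1$, since $c(\xi)$ does, and so the degree formula gives $\deg x_{2pr}=1-pr^2$. Thus in degrees greater than $1-p$ this space is at most one-dimensional, spanned by $x_0$ in degree $1$.

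Now let $P=P(Y_1,K,\fs_1)$, with $\Lambda$ coefficients. By the universal coefficient theorem, $P_k=0$ for all $k>1-p$ other than $k=1$, and $P_1$ is either $0$ or $\Lambda$. The image of $i\colon P_1\to\Lambda y$ contains $F(c(\xi))=-2y$, because $i$ commutes with the cobordism maps. So $P_1\cong\Lambda$, and its generator reduces mod $2$ to $x_0$. But $i(x_0)$ is the reduction of $F(c(\xi))$, which is zero. Therefore $i(P_1)$ is exactly $2\Lambda y$, and the same is true of $i'(P'_1)$.

Let $(Y,\fs)$ be the result of $(2-2g)$-surgery on $K\subset Y_1$. Subtracting $1/2$ from its gradings, read off from Lemma~\ref{kill} that $\HF_k(Y,\fs)=0$ for $-3\le k\le0$, that $\HF_1(Y,\fs)=\Lambda y/2\Lambda y\cong\bz/2$, and that the cobordism map from $\HF_k(Y_1,\fs_1)$ is an isomorphism for $k\ge3$. In degree $2$ this map is injective, with cokernel the kernel $\Lambda$ of $P_1\oplus P_1'\to\Lambda y$. Thus $(Y,\fs)$ is special, of height $1/2$.

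Finally kill the fundamental group. Since $Y_0$ is surgery on a trefoil, $\pi_1(Y_0)$ is normally generated by one loop. So $\pi_1(Y)$ is normally generated by three disjoint knots, namely this loop and the meridians of $J$ and $K$. Attach $2$-handles to $Y\times I$ along them, one after another, with framings as in Lemma~\ref{negative}. The result $Z$ is a simply-connected, negative definite, spin cobordism with $b_2=3$, and its outgoing end is special of height $1/2+3/4$.
\end{proof}

\section{An odd dual is not enough}

The theorem shows that the framing hypothesis in the light bulb theorem cannot be dropped, even for spheres that are topologically isotopic.

\begin{corollary*}
There is a compact simply-connected smooth $4$-manifold containing two homologous characteristic $2$-spheres $F_0$ and $F_1$, with simply-connected complements, such that
\begin{itemize}
\item[\bf 1)] $F_0$ and $F_1$ have a common embedded dual sphere of square one,
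\item[\bf 2)] $F_0$ and $F_1$ are topologically isotopic, and
\item[\bf 3)] no diffeomorphism of the manifold carries $F_0$ to $F_1$.
\end{itemize}
\end{corollary*}

\begin{proof}
Take $V$ and $S$ from the theorem, and let $F_0=\cpone$ and $F_1=S\cs\cpone$ in $V\cs\cptwo$. These are homologous since $S$ is null-homologous, and characteristic since $V$ is spin. A second projective line, chosen to miss the tube, is a common dual of square one. There is a diffeomorphism of pairs
\[
(V_S\cs\cptwo,\cpone)\cong(V\cs\cptwo,F_1)
\]
that is the identity outside a neighborhood of $S$ containing the $\cptwo$ summand \cite{melvin}, \cite[\S3]{kpr}. Thus both complements are simply-connected. Blowing down $F_0$ and $F_1$ gives $V$ and $V_S$, which proves 3).

The homeomorphism $V\to V_S$ found in Section~2 is the identity on the boundary, and preserves the classes of $2$-cycles lying away from $S$. Summing it with the identity of $\cptwo$ and composing with the diffeomorphism above gives a homeomorphism of $V\cs\cptwo$ that carries $F_0$ to $F_1$, fixes the boundary, and acts trivially on homology. Since the boundary is a connected rational homology sphere, Orson and Powell \cite{op} show that such a homeomorphism is isotopic to the identity.
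\end{proof}

\begin{remarks*}
{\bf 1)} By \cite{akmrs}, the spheres $F_0$ and $F_1$ become smoothly isotopic after a single sum with $\sts$. The corollary shows that some stabilization is needed even when an embedded common dual is present from the start.

\noindent{\bf 2)} The exotic pair $V$ and $V_S$ satisfies both $V\cs\cptwo\cong V_S\cs\cptwo$ and $V\cs\cptwobar\cong V_S\cs\cptwobar$. So the two blow-ups of a compact simply-connected $4$-manifold, even taken together, do not determine its smooth structure.
\end{remarks*}

\end{document}
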